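# Sharp curvature bounds and isometric rigidity for the Weil–Petersson metric on the universal Teichmüller space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Takhtajan and Teo proved that the universal Teichmüller space $T(1)$, with its Hilbert manifold structure, is a homogeneous Kähler–Einstein manifold of negative sectional curvature. We diagonalize its curvature tensor. The sectional curvatures fill exactly the interval $[-\frac{11}{30\pi},0)$, and we find all extremal planes. The curvature operator has spectrum $[\frac{17}{16}-\frac{64}{15\pi},0]$, absolutely continuous off its kernel. Every local isometry is induced by a quasisymmetric homeomorphism of the circle. Finally, at every point of every moduli space $\mathcal M_g$ some holomorphic sectional curvature is less than $-\frac{11}{30\pi}$, and this constant is optimal.

## 1. Introduction

Throughout, $T(1)$ carries the Hilbert manifold structure of [TT], and $T_0(1)$ is the component of the origin. Curvatures are normalized as in [TT, Te, Wo, WW]: the Riemannian metric is twice the real part of the Petersson product.

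### Known results

- Takhtajan and Teo [TT] proved that the Weil–Petersson metric on $T(1)$ is right-invariant and Kähler, with Ricci curvature $-\frac{13}{12\pi}$ and negative sectional curvature $K$. For $\mathrm{M\ddot ob}(S^1)\backslash\mathrm{Diff}_+(S^1)$, the curvature tensor had been computed earlier in [KY, BR].
- Teo [Te, Props. 4.2, 4.4] proved $K\ge-\frac3{2\pi}$ on $T(1)$, and that the holomorphic sectional curvature has supremum $0$. This is the best lower bound I know of.
- Gay-Balmaz and Ratiu [GR] proved that the curvature tensor is bounded. Huang and Wu [HW] proved that the curvature operator is bounded, non-positive and non-compact, and found its kernel.
- Masur and Wolf [MW] determined the Weil–Petersson isometries of finite-dimensional Teichmüller spaces, using the strata of the metric completion. I know of no corresponding result for $T(1)$ or $T_0(1)$.
- For a closed hyperbolic surface $X$, let $K_{\min}(X)$ be the least sectional curvature of Teichmüller space at $X$. Teo [Te, Prop. 3.3] gave a lower bound tending to $-\frac3{2\pi}$ as the systole tends to infinity; see [BW] for small systole. Wolf and Wu [WW] bounded $K_{\min}(X)$ above by a negative constant independent of the genus, provided the systole is sufficiently large.

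### New results

For $k\ge0$ put
$$c_k=\frac{24\,(k^2+7k+11)}{\pi\,(k+1)(k+2)\cdots(k+6)},\qquad\text{so that}\qquad c_0=\frac{11}{30\pi}.$$
We identify the tangent space of $T(1)$ with the Hilbert space $H$ of square-integrable holomorphic quadratic differentials on the unit disc $\mathbb D$. Its normalized reproducing kernels are
$$k_a(z)=(1-|a|^2)^2(1-\bar az)^{-4},\qquad a\in\mathbb D .$$
A Kähler curvature tensor is equivalent to a Hermitian operator on $\mathrm{Sym}^2H$, the Calabi operator [CV]. We write it as $-C$.

**Theorem A.** On $T(1)$:

1. The operator $C$ has a complete system of eigenvectors, with eigenvalues $c_0>c_2>c_4>\cdots$.
2. The set of sectional curvatures and the set of holomorphic sectional curvatures both equal $[-\frac{11}{30\pi},0)$.
3. A real $2$-plane has curvature $-\frac{11}{30\pi}$ if and only if it is one of the complex lines $\mathbb Ck_a$.

The Riemannian curvature operator $\mathcal Q$ acts on bivectors, with $\langle\mathcal Q(X\wedge Y),X\wedge Y\rangle=K(X,Y)$ for orthonormal $X,Y$. Since the metric is Kähler, $\mathcal Q$ vanishes on $\Lambda^{2,0}\oplus\Lambda^{0,2}$. Let $\Delta\le0$ be the hyperbolic Laplacian and $dA$ the hyperbolic area element.

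**Theorem B.** On $\Lambda^{1,1}$, the operator $\mathcal Q$ is unitarily equivalent to $-\rho\big(\sqrt{-\Delta-1/4}\big)$ on $L^2(\mathbb D,dA)$, where
$$\rho(\tau)=\frac1\pi\int_0^1\Big(2+x-x^2-\frac2{1+x}-\frac{x}{(1+x)^3}\Big)\cos(\tau\log x)\,\frac{dx}{\sqrt x}.$$
Its spectrum there is purely absolutely continuous and equals $[\frac{17}{16}-\frac{64}{15\pi},\,0]$. In particular $\|\mathcal Q\|=0.2956\ldots$

Let $\mathrm{QS}^\pm$ be the group of quasisymmetric homeomorphisms of $S^1$ of either orientation, and $\mathsf M^\pm$ the subgroup of hyperbolic isometries. Then $T(1)=\mathsf M^\pm\backslash\mathrm{QS}^\pm$, and $h\in\mathrm{QS}^\pm$ acts by $\mathsf R_h[w]=[w\circ h]$.

**Theorem C.** Let $U\subset T(1)$ be nonempty, open and connected. Every smooth totally geodesic isometric immersion $U\to T(1)$, and in particular every isometry onto an open set, equals $\mathsf R_h|_U$ for a unique $h\in\mathrm{QS}^\pm$. Hence
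$$\mathrm{Isom}\,T_0(1)\cong\{h\in\mathrm{QS}^\pm:[h]\in T_0(1)\}.$$

By Shen's theorem [Sh], this group is generated by complex conjugation and the absolutely continuous orientation-preserving homeomorphisms $h$ with $\log h'\in H^{1/2}$.

**Theorem D.** Let $X$ be any closed oriented hyperbolic surface.

1. Some holomorphic sectional curvature at $X$ is strictly less than $-\frac{11}{30\pi}$.
2. There is an absolute constant $C_*$ such that, if $\operatorname{sys}X\ge2$,
$$-\frac{11}{30\pi}-C_*e^{-\operatorname{sys}X}\le K_{\min}(X)<-\frac{11}{30\pi}.$$

Closed surfaces with arbitrarily large systole exist, so the constant in (1) is optimal.

The main tool is Theorem 3.3, which expresses the curvature tensor through Rankin–Cohen brackets, with no Green function. The underlying tensor product decompositions are classical [Re]. Diagonalizing an invariant two-point kernel in this way is the idea of Haldane's pseudopotentials [Ha]. Related expansions on compact quotients occur in [Ad, KMP].

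## 2. Setting

Let $\mathsf M=\mathrm{PSU}(1,1)$ and $dA=4(1-|z|^2)^{-2}d^2z$. Let $\Gamma\subset\mathsf M$ be either trivial or the group of a closed surface. For $m\ge2$ put
$$f|_mg=(f\circ g)(g')^m,\qquad d\nu_m=\tfrac{2m-1}{4\pi}(1-|z|^2)^{2m}dA .$$
Let $H_m(\Gamma)$ be the space of holomorphic $f$ on $\mathbb D$ with $f|_m\gamma=f$ for all $\gamma\in\Gamma$ and $\|f\|^2=\int_{\Gamma\backslash\mathbb D}|f|^2d\nu_m<\infty$. For trivial $\Gamma$ we write $H_m$, and $H=H_2$. In $H_m$ we have $\|z^n\|^2=n!/(2m)_n$, where $(x)_n$ is the rising factorial.

After the reflection $z\mapsto1/\bar z$, the harmonic Beltrami differentials of [TT] become
$$\mu_f=\sqrt{3/(4\pi)}\,(1-|z|^2)^2f,\qquad f\in H_2(\Gamma),$$
up to a fixed unimodular factor that cancels below. This identifies the holomorphic tangent space isometrically with $H_2(\Gamma)$.

Put $\eta=\sinh^{-2}(d(z,w)/2)$, where $d$ is hyperbolic distance. By [TT, §2.4], the operator $G=2(2-\Delta)^{-1}$ has kernel
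$$G=\frac1{2\pi}\Big[\Big(1+\frac2\eta\Big)\log(1+\eta)-2\Big]=\frac1{2\pi}\int_0^1\frac{x(1-x)}{(x+1/\eta)^2}\,dx. \tag{2.1}$$
It satisfies $\int G(z,w)\,dA(w)=1$. Also $G\big((1-\Delta/2)u\big)=u$ whenever $u$ and $\Delta u$ are smooth and bounded. The last expression in (2.1) shows that $G$ increases with $\eta$ and that $0<G\le\eta^2/(12\pi)$.

Our starting point is the curvature formula of Tromba and Wolpert [Tr, Wo], proved for $T(1)$ in [TT, §7.2]. Writing $S(f_1,f_2,f_3,f_4)=-R(f_1,\bar f_2,f_3,\bar f_4)$ and $\mu_j=\mu_{f_j}$, it reads
$$S(f_1,f_2,f_3,f_4)=\int_{\Gamma\backslash\mathbb D}\big[G(\mu_1\bar\mu_2)\,\mu_3\bar\mu_4+G(\mu_1\bar\mu_4)\,\mu_3\bar\mu_2\big]\,dA. \tag{2.2}$$
If $\|f\|=\|g\|=1$ and $\operatorname{Re}\langle f,g\rangle=0$, the real plane spanned by $f,g$ has curvature given by [TT, §7.3]
$$-K(f,g)=\tfrac12\big[S(f,g,g,f)-\operatorname{Re}S(f,g,f,g)\big]. \tag{2.3}$$

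Regard $F\in H_2(\Gamma)\otimes H_2(\Gamma)$ as a holomorphic function on $\mathbb D^2$. For a measurable function $\psi\ge0$ of $d(z,w)$, set
$$I_\psi(F)=\int_{z\in\Gamma\backslash\mathbb D}\int_{w\in\mathbb D}\psi\,|F(z,w)|^2\,d\nu_2(w)\,d\nu_2(z).$$
With $f\odot g=\frac12(f\otimes g+g\otimes f)$, formula (2.2) says
$$S(f_1,f_2,f_3,f_4)=\langle C(f_1\odot f_3),f_2\odot f_4\rangle,\qquad \langle CF,F\rangle=2I_G(F) \tag{2.4}$$
for symmetric $F$.

## 3. The curvature tensor and Rankin–Cohen brackets

Let $u_k=(z-w)^k/\|(z-w)^k\|_{H\otimes H}$. Define
$$D_kF(z)=d_k\sum_{j=0}^k(-1)^j\binom{k+3}{j}\binom{k+3}{k-j}\big(\partial_z^{k-j}\partial_w^jF\big)(z,z),$$
where $d_k>0$ is chosen so that $D_ku_k=1$. In particular $D_0F(z)=F(z,z)$. Interchanging $z$ and $w$ multiplies $D_kF$ by $(-1)^k$.

Put $(F|g)(z,w)=F(gz,gw)g'(z)^2g'(w)^2$. The classical covariance of Rankin–Cohen brackets [Co, Za] states that
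$$D_k(F|g)=(D_kF)|_{k+4}\,g\qquad(g\in\mathsf M).$$

In weight $m$, let $L_-=\partial_z$ and $L_+=z^2\partial_z+2mz$. The Möbius vector field $(b-\bar bz^2)\partial_z$ acts by $bL_--\bar bL_+$. On functions of two variables, let $L_\pm$ be the sum of the weight $2$ operators in $z$ and in $w$. By covariance, $D_k$ intertwines these operators. Moreover $D_ku_l=0$ for $l\ne k$, either by degree or by vanishing on the diagonal. Hence
$$D_k(L_+^ju_l)=\delta_{kl}\,(2k+8)_j\,z^j. \tag{3.1}$$

**Proposition 3.1.** Put $\widehat\psi(k)=\int_{\mathbb D^2}\psi|u_k|^2d\nu_2\,d\nu_2$. For every $F\in H_2(\Gamma)\otimes H_2(\Gamma)$,
$$I_\psi(F)=\sum_{k\ge0}\widehat\psi(k)\,\|D_kF\|^2_{H_{k+4}(\Gamma)}. \tag{3.2}$$
For trivial $\Gamma$, the map $F\mapsto(D_kF)_k$ is unitary from $H\otimes H$ onto $\bigoplus_kH_{k+4}$.

*Proof.* If $\Gamma$ is trivial, assume at first that $F$ is a polynomial. Normalize Haar measure on $\mathsf M$ so that $g\mapsto g(0)$ pushes it to $dA$. Let $a_{k,j}(g)$ be the coefficient of $z^j$ in $D_k(F|g)$, and put $a_{k,-1}=0$.

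These are smooth functions in $L^2(\Gamma\backslash\mathsf M)$. This is clear in the compact case. In the polynomial case, Cauchy's estimate gives $a_{k,j}(g)=O\big((1-|g(0)|^2)^{k+4}\big)$.

The operators $L_\pm$ correspond to left-invariant complex vector fields $X_\pm$ on $\mathsf M$, and
$$X_-a_{k,j}=(j+1)a_{k,j+1},\qquad X_+a_{k,j}=(2k+7+j)a_{k,j-1}.$$
The real fields $bX_--\bar bX_+$ generate measure-preserving flows. Thus $X_+$ and $X_-$ are adjoint on the span of the $a_{k,j}$. For $i>j$ this gives
$$i!\,\langle a_{k,i},a_{l,j}\rangle=\langle a_{k,0},X_+^ia_{l,j}\rangle=0 .$$
It also gives $(j+1)\|a_{k,j+1}\|^2=(2k+8+j)\|a_{k,j}\|^2$. Therefore
$$\|a_{k,j}\|^2=\frac{(2k+8)_j}{j!}\,\frac{4\pi}{2k+7}\,\|D_kF\|^2. \tag{3.3}$$

Fix $n$. The coefficients of $z^{n-k}$ in $D_kF$, for $0\le k\le n$, depend only on the degree $n$ Taylor part of $F$. By (3.1) they form a basis of the dual of the space of homogeneous polynomials of degree $n$. So the coefficient of $w^n$ in $(F|g)(0,w)$ is $\sum_{k\le n}\alpha_{nk}a_{k,n-k}(g)$, with universal constants $\alpha_{nk}$.

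Using polar coordinates in $w$, and then the orthogonality just proved, we get
$$\begin{aligned}
I_\psi(F)&=\frac3{4\pi}\int_{\Gamma\backslash\mathsf M}\int_{\mathbb D}\psi(0,w)\,|(F|g)(0,w)|^2\,d\nu_2(w)\,dg\\
&=\frac3{4\pi}\sum_n\Big(\int_{\mathbb D}\psi(0,w)|w|^{2n}d\nu_2\Big)\sum_{k\le n}|\alpha_{nk}|^2\|a_{k,n-k}\|^2 .
\end{aligned}$$
By (3.3) this equals $\sum_kw_k\|D_kF\|^2$, where $w_k\in[0,\infty]$ depends on $\psi$ but not on $\Gamma$ or $F$. Taking $\Gamma$ trivial and $F=u_k$ shows that $w_k=\widehat\psi(k)$.

Now let $\Gamma$ be trivial. The case $\psi=1$ shows that $(D_k)_k$ is isometric on polynomials, and its range is dense by (3.1). Norm convergence implies locally uniform convergence, so the unitary extension is still given by the differential operators $D_k$. Formula (3.2) extends to all $F$ by continuity when $\psi$ is bounded, and then to all $\psi$ by monotone convergence. ∎

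**Lemma 3.2.** Put $h=k+4$ and
$$q_h(\eta)=\int_0^1\frac{(x(1-x))^{h-1}}{(x+\eta)^h}\,dx .$$
Under the probability measure $|u_k|^2d\nu_2\,d\nu_2$, the variable $\eta$ has a density $p_k$ proportional to $\eta^2q_h(\eta)$. The ratio $p_k/p_0$ is non-increasing, and $2\widehat G(k)=c_k$.

*Proof.* Substitute $w=(z-\zeta)/(1-\bar z\zeta)$ and put $t=|\zeta|^2=1/(1+\eta)$. Up to a constant, the measure becomes
$$t^k(1-t)^2\,|1-\bar z\zeta|^{-2h}\,d\nu_h(z)\,d^2\zeta .$$
Expanding in powers of $z$ gives $\int|1-\bar z\zeta|^{-2h}d\nu_h(z)={}_2F_1(h,h;2h;t)$. By Euler's integral, $t^h\,{}_2F_1(h,h;2h;t)$ is a constant multiple of $q_h(\eta)$. Since $t^{-4}(1-t)^2|dt|=\eta^2|d\eta|$, the first assertion follows.

The function $q_h(\eta)$ equals $2Q_{h-1}(1+2\eta)$, where $Q_n$ is the Legendre function of the second kind. Thus
$$\mathcal Lq_h=Nq_h,\qquad \mathcal L=\partial_\eta\,\eta(1+\eta)\,\partial_\eta,\qquad N=h(h-1).$$
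At $0$ we have $q_h=O(|\log\eta|)$ and $q_h'=O(1/\eta)$. At infinity, $q_h=O(\eta^{-h})$ and $q_h'=O(\eta^{-h-1})$.

The Wronskian $W=\eta(1+\eta)(q_h'q_4-q_hq_4')$ satisfies $W'=(N-12)q_hq_4\ge0$ and $W(\infty)=0$. So $W\le0$, which proves the second assertion.

For the third, write $[\phi]=\int_0^\infty\phi\,q_h\,d\eta$ and $D=N(N-2)(N-6)$. Two beta integrals give $[\eta^{p-1}]=\Gamma(p)^2\Gamma(h-p)/\Gamma(h+p)$ for $0<p<h$. In particular
$$[1]=\frac1N,\qquad[\eta]=\frac1{N(N-2)},\qquad[\eta^2]=\frac4D. \tag{3.4}$$

Let $\ell=\log(1+\eta)$, $P_0=1$, $P_1=1+2\eta$ and $P_2=1+6\eta+6\eta^2$. Then
$$\mathcal L(P_j\ell)=j(j+1)P_j\ell+2\eta P_j'+P_j .$$
Integration by parts gives $[\mathcal L(P_j\ell)]=N[P_j\ell]$. The boundary terms vanish because $\ell(0)=0$ and $h\ge4$. Hence
$$[\ell]=\frac1{N^2},\qquad[P_1\ell]=\frac{N+4}{N(N-2)^2},\qquad[P_2\ell]=\frac{N^2+10N+24}{D\,(N-6)} .$$
By (2.1), $2\pi\eta^2G=\big(\frac16P_2+\frac12P_1-\frac23\big)\ell-2\eta^2$. Therefore
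$$D\,[2\pi\eta^2G]=\frac{20}{N-6}-\frac{12}{N-2}-\frac8N=\frac{96(N-1)}D .$$
Dividing by $D[\eta^2]=4$, we obtain
$$2\widehat G(k)=\frac{24}{\pi}\cdot\frac{N-1}{N-2}\cdot\frac1{N(N-6)}=c_k .\qquad∎$$

The last expression is strictly decreasing for $N\ge12$, so $c_k$ is strictly decreasing in $k$. Combining (2.4), Proposition 3.1 and Lemma 3.2, and polarizing, gives the following formula.

**Theorem 3.3.** On $T(1)$, and on the Teichmüller space of every closed hyperbolic surface,
$$R(f_1,\bar f_2,f_3,\bar f_4)=-\sum_{k\text{ even}}c_k\,\big\langle D_k(f_1\otimes f_3),\,D_k(f_2\otimes f_4)\big\rangle_{H_{k+4}(\Gamma)} .$$

## 4. Proof of Theorem A

**Lemma 4.1.** For either type of $\Gamma$, if $0\le C\le c$ with $c>0$, then $K\ge-c$. Equality is possible only on complex lines.

*Proof.* Take $f,g$ as in (2.3) and write $\langle f,g\rangle=is$, with $s\in[-1,1]$. Put $x=f\otimes f$ and $y=g\otimes g$. Then
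$$\|f\odot g\|^2=\tfrac12(1+s^2),\qquad\|x-y\|^2=2(1+s^2).$$
Since $C\ge0$, we have $-\operatorname{Re}\langle Cx,y\rangle\le\frac14\langle C(x-y),x-y\rangle$. By (2.3) and (2.4),
$$-K(f,g)\le\frac c2\Big(\|f\odot g\|^2+\frac14\|x-y\|^2\Big)=\frac c2(1+s^2)\le c .$$
Equality forces $s=\pm1$, that is, $g=\mp if$. ∎

**Lemma 4.2.** If $f\not\equiv0$ is holomorphic on $\mathbb D$ and $D_2(f\otimes f)=0$, then $f=(\alpha+\beta z)^{-4}$ for constants $\alpha,\beta$.

*Proof.* The equation is $4ff''=5(f')^2$. Near a point where $f\ne0$, it says $(f^{-1/4})''=0$. Now continue analytically. ∎

Let $\Gamma$ be trivial. Proposition 3.1 identifies $\mathrm{Sym}^2H$ with $\bigoplus_{k\text{ even}}H_{k+4}$. By Theorem 3.3, $C$ acts on the $k$-th summand by $c_k$. This proves (1).

Lemma 4.1 now gives $K\ge-c_0$. Equality holds exactly on the lines $\mathbb Cf$ for which $D_k(f\otimes f)=0$ for all $k>0$. By Lemma 4.2 such an $f$ is $(\alpha+\beta z)^{-4}$. This lies in $H$ only if $|\beta|<|\alpha|$, so $f\in\mathbb Ck_a$ for some $a$.

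Conversely, $k_0\otimes k_0=u_0$, and $k_a=k_0|_2g$ for $g(z)=(z-a)/(1-\bar az)$. So every line $\mathbb Ck_a$ is extremal. This proves (3).

All sectional curvatures are negative [TT]. The holomorphic sectional curvature is continuous on the connected unit sphere of $H$, has minimum $-c_0$, and has supremum $0$ by [Te, Prop. 4.4]. This proves (2). ∎

## 5. Proof of Theorem B

Identify $\Lambda^{1,1}$ with $H\otimes\bar H$. Then $\mathcal Q=-\mathcal S$, where
$$\langle\mathcal S(f_1\otimes\bar f_2),f_4\otimes\bar f_3\rangle=S(f_1,f_2,f_3,f_4).$$

### Step 1. Reduction to two radial kernels

We work in the upper half-plane $\mathbb U$, where tangent vectors are the functions $y^2\phi(x+iy)$ in $L^2(dA)$ with $\phi$ holomorphic. The Paley–Wiener theorem identifies $H$ with $L^2(0,\infty)$ through
$$\mu_f(x+iy)=\frac1{\sqrt{2\pi}}\int_0^\infty f(p)\chi_p(y)e^{ipx}dp,\qquad\chi_p(y)=2p^{3/2}y^2e^{-py}.$$
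For $b=u+iv$ we have $\mu_f(b)=\langle f,E_b\rangle$, where $E_b(p)=(2\pi)^{-1/2}\chi_p(v)e^{-ipu}$ and $\|E_b\|^2=\frac3{4\pi}$.

Represent $f\otimes\bar g$ by the function $\mu_f(z)\overline{\mu_g(w)}$. For $A\in H\otimes\bar H$ put $\sigma A(z)=A(z,z)$. The map $\sigma$ is injective, because a function holomorphic in $z$ and antiholomorphic in $w$ is determined by its diagonal. By (2.2),
$$\langle\mathcal SA,A\rangle=\langle G\sigma A,\sigma A\rangle+\iint G(z,w)|A(z,w)|^2\,dA\,dA\ \ge0 .$$
The estimate $|A(z,w)|^2\le\frac3{4\pi}\int|A(z,w')|^2dA(w')$ shows that $\sigma:H\otimes\bar H\to L^2(dA)$ and $\mathcal S$ are bounded.

The operators $\sigma\sigma^*$ and $\sigma\mathcal S\sigma^*$ have kernels
$$\beta(a,b)=|\langle E_a,E_b\rangle|^2,\qquad\kappa(a,b)=S(E_a,E_a,E_b,E_b).$$
Both are non-negative and depend only on $d(a,b)$.

We use the standard spectral theory of the hyperbolic plane [He]. The Laplacian has purely absolutely continuous spectrum, parametrized by $-\Delta=\frac14+\tau^2$ with $\tau\ge0$. An integrable radial kernel $\kappa$ acts as the multiplier $\tilde\kappa(\frac12+i\tau)$, where
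$$\tilde\kappa(s)=\int_{\mathbb U}\kappa(i,b)\,(\operatorname{Im}b)^s\,dA(b).$$

### Step 2. Horizontal averages

After Fourier transform in $x$, the operator $G$ becomes the family of positive operators $G_\xi=2(2+\xi^2y^2-y^2\partial_y^2)^{-1}$ on $L^2(dy/y^2)$. Define
$$2\pi\,\Phi(p,q)=\langle G_0\chi_p^2,\chi_q^2\rangle+\langle G_{p-q}(\chi_p\chi_q),\chi_p\chi_q\rangle .$$
This function is positive and symmetric. With $f=E_i$, we claim that
$$\begin{aligned}
\int_{\mathbb R}\beta(i,u+iv)\,du&=\int|f(p)|^2\chi_p(v)^2\,dp,\\
\int_{\mathbb R}\kappa(i,u+iv)\,du&=\iint|f(p)|^2\chi_q(v)^2\,\Phi(p,q)\,dp\,dq .
\end{aligned} \tag{5.1}$$
The first identity is Plancherel's theorem. For the second, write $\mu_b=\mu_{E_b}$, so that
$$\kappa(i,b)=\langle G|\mu_f|^2,|\mu_b|^2\rangle+\|G^{1/2}(\mu_f\bar\mu_b)\|^2 .$$

Plancherel gives
$$\int|\mu_b(x+iy)|^2du=\frac1{2\pi}\int\chi_q(v)^2\chi_q(y)^2dq,\qquad\int|\mu_f(x+iy)|^2dx=\int|f(p)|^2\chi_p(y)^2dp .$$
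By Tonelli's theorem, the first term of $\kappa$ therefore contributes the first term of $\Phi$.

Extend $f$ by zero to $p\le0$. The unitary Fourier transform of $\mu_f\bar\mu_b$ in $x$, at frequency $\xi$, is
$$\frac1{2\pi}\int f(q+\xi)\,\chi_q(v)\,e^{iqu}\,\chi_{q+\xi}(y)\chi_q(y)\,dq .$$
Apply $G_\xi^{1/2}$, use Plancherel in $u$, integrate over $\xi$, and put $p=q+\xi$. This gives the second term of $\Phi$ and proves (5.1).

### Step 3. Computation of $\Phi$

For $\alpha>\xi\ge0$ put $\delta=\alpha^2-\xi^2$ and
$$V(y)=\frac{8\alpha}{\delta^3}\Big[e^{-\xi y}\Big(\xi+\frac1y\Big)-e^{-\alpha y}\Big(\alpha+\frac1y\Big)\Big]-e^{-\alpha y}\Big(\frac{y^2}\delta+\frac{4\alpha y}{\delta^2}\Big).$$
This function is bounded, and differentiation gives $-V''+(\xi^2+2y^{-2})V=y^2e^{-\alpha y}$. Applying the inversion property of $G$ to $V(y)e^{i\xi x}$ gives $G_\xi(y^4e^{-\alpha y})=2V$. Hence, for $\gamma>0$,
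$$\langle G_\xi(y^4e^{-\alpha y}),y^4e^{-\gamma y}\rangle=\frac{16\alpha}{\delta^3}\Big[\frac{\gamma+3\xi}{(\gamma+\xi)^3}-\frac{\gamma+3\alpha}{(\gamma+\alpha)^3}\Big]-\frac{48\alpha}{\delta^2(\alpha+\gamma)^4}-\frac{48}{\delta(\alpha+\gamma)^5}.$$

Let $p\ge q$. Substitute $(\xi,\alpha,\gamma)=(0,2p,2q)$ and $(p-q,p+q,p+q)$, and multiply by $16p^3q^3$. The two terms of $2\pi\Phi$ come out as
$$\frac{2pq}{(p+q)^3}+\frac{6p^2q^2}{(p+q)^5}$$
and
$$\frac{(p+q)(2p-q)}{p^3}-\frac2{p+q}-\frac{3pq}{(p+q)^3}-\frac{6p^2q^2}{(p+q)^5}.$$
So $\Phi$ is homogeneous of degree $-1$, and for $0<x\le1$,
$$2\pi\,\Phi(1,x)=2+x-x^2-\frac2{1+x}-\frac x{(1+x)^3}.$$
In particular $\Phi(1,x)=O(x)$ as $x\to0$.

### Step 4. The multiplier

Let $0\le\operatorname{Re}s\le1$. By symmetry and homogeneity,
$$\int_0^\infty\Phi(p,q)q^{-s}dq=m(s)p^{-s},\qquad m(s)=\int_0^1\Phi(1,x)(x^{-s}+x^{s-1})\,dx .$$
Also $\int_0^\infty\chi_q(v)^2v^{s-2}dv=\frac12\Gamma(3+s)(2q)^{-s}$ and $|f(p)|^2=\frac2\pi p^3e^{-2p}$. Integrating (5.1) against $v^{s-2}dv$ gives
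$$\tilde\beta(s)=\frac{\Gamma(3+s)\Gamma(4-s)}{16\pi},\qquad\tilde\kappa(s)=m(s)\,\tilde\beta(s).$$
(The first formula is the classical multiplier of the Berezin transform.) The case $s=0$ shows that both kernels are integrable. Note that $m(\frac12+i\tau)=\rho(\tau)$.

Since $\tilde\beta$ has no zeros, $B=\sigma\sigma^*$ is injective. As $\sigma$ is also injective, its polar decomposition is $\sigma=B^{1/2}\mathcal U$ with $\mathcal U$ unitary. Put $T=\rho\big(\sqrt{-\Delta-1/4}\big)$. Then
$$B^{1/2}\,\mathcal U\mathcal S\mathcal U^*B^{1/2}=\sigma\mathcal S\sigma^*=B^{1/2}\,T\,B^{1/2}.$$
The operator $B^{1/2}$ is injective with dense range, so $\mathcal U\mathcal S\mathcal U^*=T$.

We have $\rho\ge0$ because $\mathcal S\ge0$, and $\rho\le\rho(0)$ because $\Phi>0$. By the Riemann–Lebesgue lemma, $\rho(\tau)\to0$ as $\tau\to\infty$. Hence the spectrum of $T$ is $[0,\rho(0)]$.

The function $\rho$ is real-analytic and nonconstant, so preimages of null sets are null. The spectrum is therefore purely absolutely continuous. Finally, substituting $x=t^2$,
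$$\rho(0)=\frac2\pi\Big(\frac{32}{15}-\frac\pi2-\frac\pi{32}\Big)=\frac{64}{15\pi}-\frac{17}{16}.\qquad∎$$

*Remark.* Since $\int E_b\otimes\bar E_b\,dA(b)$ is the identity of $H$, the number $-m(0)$ is the Ricci curvature. Direct integration gives $m(0)=\frac{13}{12\pi}$, which recovers the Einstein constant of [TT].

## 6. Proof of Theorem C

### Smoothness

We will differentiate the curvature tensor. Real-analyticity of the metric is stated without proof in [TT, §4.2], so we include an argument.

**Lemma 6.1.** The Weil–Petersson metric on $T(1)$ is real-analytic.

*Proof.* By right-invariance we may work in the Bers chart near $0$. Let $\mathbb L$ be the lower half-plane. By [TT, §7.1], the metric at a small harmonic Beltrami differential $\lambda$ on $\mathbb U$ is
$$g_{\mu\bar\nu}(\lambda)=\frac{12}\pi\int_{\mathbb U}\int_{\mathbb L}\mu(z)\overline{\nu(\bar\zeta)}\,P(z,\zeta)\,d^2\zeta\,d^2z,\qquad P=\frac{\partial w(z)^2\,\partial w(\zeta)^2}{(w(z)-w(\zeta))^4}.$$
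Here $w=w_\lambda$ is the normalized quasiconformal map that is symmetric in $\mathbb R$.

Now let $w$ instead have independent small harmonic Beltrami coefficients $\lambda_1$ on $\mathbb U$ and $\lambda_2$ on $\mathbb L$. Put $e(z)=\operatorname{dist}(w(z),w(\mathbb R))$. A change of variables gives
$$\int_{\mathbb L}|P|\,d^2\zeta\lesssim\frac{|\partial w(z)|^2}{e(z)^2}.$$
On $\mathbb U$, the map $w$ is $w_{\lambda_1}$ followed by a conformal map. Koebe's theorem and [TT, Lemma 3.5] give, respectively, the two inequalities
$$\frac{|\partial w(z)|}{e(z)}\le\frac{2\,|\partial w_{\lambda_1}(z)|}{\operatorname{Im}w_{\lambda_1}(z)}\lesssim\frac1{\operatorname{Im}z}.$$
The same estimates hold with the half-planes exchanged. By Cauchy–Schwarz, the form with kernel $P$ is uniformly bounded on $L^2(dA)$.

For bounded compactly supported $\mu,\nu$, this form is holomorphic in $(\lambda_1,\lambda_2)$, because $w$ depends holomorphically on its Beltrami coefficient, locally uniformly and in $W^{1,2}_{\rm loc}$ [AB]. Together with the uniform bound, this gives holomorphy in operator norm. Restricting to $\lambda_2(\zeta)=\overline{\lambda_1(\bar\zeta)}$ proves the lemma. ∎

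### The maps $\mathsf R_h$ are isometries

For normalized orientation-preserving $h$, this is the right-invariance in [TT].

For $g\in\mathsf M^\pm$, the map $\mathsf R_g$ fixes $0$ and acts in the Bers chart by a real-linear isometry $\pi(g)$ of $H$. Explicitly, $\pi(g)f=f|_2g$ for $g\in\mathsf M$, and complex conjugation acts by $f\mapsto\overline{f(\bar z)}$.

For general $h$ and normalized $w$, write $w\circ h=g\circ w'$ with $g\in\mathsf M^\pm$ and $w'$ normalized. Then $\mathsf R_h=\mathsf R_{w'}\mathsf R_g\mathsf R_w^{-1}$. So $\mathsf R_h$ is smooth near $[w]$ and has isometric derivative there.

### Symmetries of the curvature tensor

The next argument is in the spirit of Wigner's theorem.

**Lemma 6.2.** Let $A:H\to H$ be a real-linear isometric embedding that preserves sectional curvature. Then $A=e^{i\theta}\pi(g)$ for some $\theta\in\mathbb R$ and $g\in\mathsf M^\pm$.

*Proof.* By Theorem A(3), $A$ maps each plane $\mathbb Ck_a$ onto some $\mathbb Ck_{\phi(a)}$. So $A(ik_a)=\pm iAk_a$. The sign is continuous in $a$, hence constant. The $k_a$ span a dense subspace, so $A$ is complex linear or antilinear. Now
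$$\langle k_a,k_b\rangle=\frac{(1-|a|^2)^2(1-|b|^2)^2}{(1-\bar ab)^4},\qquad|\langle k_a,k_b\rangle|=\cosh^{-4}\frac{d(a,b)}2 .$$
Thus $\phi$ preserves hyperbolic distance, and $\phi\in\mathsf M^\pm$. After composing with some $\pi(g)$, we may assume $Ak_a=\lambda(a)k_a$ with $|\lambda(a)|=1$.

The number $\langle k_a,k_0\rangle$ is real and positive, so it is preserved in both the linear and the antilinear case. Hence $\lambda$ is constant. If $A$ were antilinear, all $\langle k_a,k_b\rangle$ would then be real, which is false. So $A$ is a scalar. ∎

**Lemma 6.3.** $\nabla R\ne0$ at every point of $T(1)$.

*Proof.* Otherwise $\nabla R\equiv0$, by homogeneity. The Ricci identity then shows that each endomorphism $R(X,Y)$ annihilates $R$ as a derivation. So $\exp(tR(X,Y))$ preserves $R$.

Let $e_n=z^n/\|z^n\|$. The endomorphism $R(e_0,ie_0)$ is a nonzero real multiple of $iM$, where $\langle Mf,g\rangle=S(e_0,e_0,f,g)$. By rotation invariance,
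$$Me_n=b_ne_n,\qquad b_n=\langle C(e_0\odot e_n),e_0\odot e_n\rangle .$$
Theorem A gives $b_0=c_0$, and $0\le b_n\le c_0/2$ for $n\ge1$.

Since $e^{itM}$ preserves the metric and the curvature, it maps $k_{1/2}$ to a multiple of some $k_a$. Comparing Taylor coefficients shows that $(e^{itb_n})_n$ is a geometric progression for every real $t$. Hence $(b_n)$ is an arithmetic progression. Being bounded, it is constant, which contradicts $b_1\le b_0/2$. ∎

### Conclusion of the proof

Let $\Psi:U\to T(1)$ be a totally geodesic isometric immersion. By the Gauss equation it preserves sectional curvature. By Lemma 6.2 its derivative is onto at each point, so $\Psi$ is a local isometry. Composing on both sides with maps $\mathsf R_h$, we may assume
$$0\in U,\qquad\Psi(0)=0,\qquad d\Psi_0=e^{i\theta}.$$

For each real tangent vector $V$, the tensor $\nabla_VR$ has the symmetries of a Kähler curvature tensor. It is therefore unchanged when its four arguments are multiplied by $e^{i\theta}$. Since $\Psi$ preserves $\nabla R$, we get $\nabla_{e^{i\theta}V}R=\nabla_VR$ for all $V$.

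If $e^{i\theta}\ne1$, every tangent vector has the form $e^{i\theta}V-V$. Then $\nabla R=0$ at the origin, contrary to Lemma 6.3. So $d\Psi_0$ is the identity.

The set on which $\Psi$ and the identity have the same $1$-jet is closed. It is also open, because local isometries commute with the exponential map. Hence $\Psi$ is the identity on $U$.

For uniqueness, suppose $\mathsf R_h$ is the identity on a nonempty open set. After conjugating, we may assume the set contains $0$. Then $h\in\mathsf M^\pm$ and $\pi(h)=1$, so $h$ is the identity.

Finally, $\mathsf R_h$ preserves the component $T_0(1)$ exactly when $[h]=\mathsf R_h(0)$ lies in it. ∎

## 7. Proof of Theorem D

Let $X=\Gamma\backslash\mathbb D$ have genus $g$.

### Part (1)

A unit vector $f\in H_2(\Gamma)$ has $4g-4>0$ zeros on $X$. So $D_2(f\otimes f)\ne0$ by Lemma 4.2. Theorem 3.3 then gives
$$-K(f,if)>c_0\,\|f^2\|^2_{H_4(\Gamma)}. \tag{7.1}$$
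It remains to find a unit vector $f$ with $\|f^2\|\ge1$.

For an orthonormal basis $(f_j)$ of $H_m(\Gamma)$, put
$$B_m(x)=\sum_j|f_j(x)|^2(1-|x|^2)^{2m}=\max_{\|f\|=1}|f(x)|^2(1-|x|^2)^{2m}.$$
By Riemann–Roch, $\dim H_m(\Gamma)=(2m-1)(g-1)$. Hence
$$\int_XB_m\,dA=4\pi(g-1)=\operatorname{Area}X .$$
By Cauchy–Schwarz, $\int_XB_2^2\,dA\ge\operatorname{Area}X=\int_XB_4\,dA$. Since $B_2>0$ outside a finite set, there is a point $x$ with $B_2(x)>0$ and $B_2(x)^2\ge B_4(x)$.

Choose a unit vector $f$ attaining $B_2(x)$. Then
$$B_2(x)^2=|f(x)^2|^2(1-|x|^2)^8\le B_4(x)\|f^2\|^2\le B_2(x)^2\|f^2\|^2 .$$
So $\|f^2\|\ge1$, and (7.1) proves (1).

### Part (2)

Put $r=\frac12\operatorname{sys}X\ge1$. All implied constants below are absolute. By Lemma 4.1 it suffices to show that $C\le c_0+O(e^{-2r})$.

Let $\chi$ be the indicator function of $\{d(z,w)<r\}$. This set is $\{\eta>\eta_r\}$, where $\eta_r=\sinh^{-2}(r/2)$. For $F\in H_2(\Gamma)\otimes H_2(\Gamma)$, folding the $w$-integral onto $X$ gives
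$$I_\psi(F)\le\|F\|^2\,\sup_{z,w}\sum_{\gamma\in\Gamma}\psi(z,\gamma w). \tag{7.2}$$
Distinct points of a $\Gamma$-orbit are at least $2r$ apart. In particular $I_\chi(F)\le\|F\|^2$.

*The near part.* As functions of $\eta$, the kernel $G$ is increasing and $p_k/p_0$ is non-increasing. Chebyshev's integral inequality for the measure $\chi\,p_0\,d\eta$ gives
$$\widehat{G\chi}(k)\le\frac{\widehat{G\chi}(0)}{\widehat\chi(0)}\,\widehat\chi(k)\le\frac{c_0}{2\widehat\chi(0)}\,\widehat\chi(k).$$
Applying Proposition 3.1 to both $G\chi$ and $\chi$, we obtain
$$2I_{G\chi}(F)\le\frac{c_0}{\widehat\chi(0)}\,I_\chi(F)\le\frac{c_0}{\widehat\chi(0)}\,\|F\|^2 .$$
By (3.4) with $N=12$,
$$1-\widehat\chi(0)\le\eta_r^2\,\frac{[1]}{[\eta^2]}=15\,\eta_r^2 .$$
Also $\widehat\chi(0)$ is bounded below by its positive value at $r=1$. Thus
$$2I_{G\chi}(F)\le\big(c_0+O(e^{-2r})\big)\|F\|^2 .$$

*The far part.* Fix $z$ and an integer $j\ge0$. Take two distinct points of an orbit whose distances $d_1,d_2$ from $z$ lie in $[r+j,r+j+1)$. Let $\vartheta$ be the angle they subtend at $z$. The hyperbolic law of cosines gives
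$$\sinh^2r\le\sinh^2\frac{d_1-d_2}2+\sinh d_1\sinh d_2\,\sin^2\frac\vartheta2 .$$
Since $r\ge1$, this forces $\vartheta\gtrsim e^{-j}$. So the shell contains $O(e^j)$ orbit points.

At each of them, $G\le\eta^2/(12\pi)=O(e^{-2r-2j})$. Summing over $j$ and using (7.2) gives
$$I_{G(1-\chi)}(F)=O(e^{-2r})\,\|F\|^2 .$$

Adding the two parts and using (2.4) gives $C\le c_0+O(e^{-\operatorname{sys}X})$. This is the lower bound in (2). The upper bound is (1). ∎
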